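\documentclass[12pt,twoside,reqno]{amsart}
\usepackage[margin=1.0 in]{geometry}
\usepackage{amssymb,enumitem,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\title[The height of permanental ideals]{On the height of permanental ideals and the distribution of the permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the height of every permanental ideal of a generic matrix in characteristic different from $2$. If $r\le m\le n$ and $r<n$, the $r\times r$ permanents of a generic $m\times n$ matrix generate an ideal of height $(m-r+1)n$. In particular, the singular locus of the $n\times n$ permanent has codimension $2n$, which settles a problem going back to von zur Gathen. The maximal permanents of a $k\times(k+1)$ matrix form a regular sequence, as conjectured by Boralevi, Carlini, Micha\l ek and Ventura. A counting version of the argument proves the conjecture that the permanent of a random matrix over a finite field of odd order is asymptotically uniform, with an exponentially small error.
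\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\F$ be a field, let $A=(a_{ij})$ be an $m\times n$ matrix of indeterminates, and let $P_r(m,n)\subseteq\F[a_{ij}]$ be the ideal generated by the permanents of the $r\times r$ submatrices of $A$. This is called a \textit{permanental ideal}. The ideal of $r\times r$ minors is classically known to have height $(m-r+1)(n-r+1)$. That computation rests on row and column operations, which do not preserve permanents, and the height of $P_r(m,n)$ has been found in only a few cases.

The best known instance of the problem is $P_{n-1}(n,n)$, which defines the singular locus of the hypersurface $\per(A)=0$. Matrices with two zero rows show that its height is at most $2n$. In his 1987 work on the permanent versus determinant problem, von zur Gathen \cite{vzG} proved that the height is at least $5$ when $n\ge3$ and $\operatorname{char}\F\neq2$. For $n=3$ and $n=4$ the values are $6$ and $8$ (see \cite{ABV}), and the general problem is discussed in Section 6.3 of \cite{Landsberg}. Boralevi, Carlini, Micha\l ek and Ventura \cite{BCMV} raised the lower bound to $6$ for $n\ge6$. We know of no earlier lower bound that grows with $n$.

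For other sizes, Laubenbacher and Swanson \cite{LS} gave a primary decomposition when $r=2$, and Kirkup \cite{Kirkup} studied the minimal primes when $r=3$. It is conjectured in \cite{BCMV} that $P_k(k,k+1)$ is a complete intersection. The authors prove this for $k\le4$, and show that it would give $P_k(k,n)$ height $n$ for all $n>k$.

Our first result answers all of these questions on heights. By transposing we may assume $m\le n$, and when $r=m=n$ the ideal is principal.

\begin{theorem}\label{main}
Assume $\operatorname{char}\F\ne2$. If $1\le r\le m\le n$ and $r<n$, then $P_r(m,n)$ has height $(m-r+1)n$.
\end{theorem}

The same ideals govern a question in probability. Once the first $n-1$ rows of a uniformly random $n\times n$ matrix over $\F_q$ are chosen, its permanent is uniform unless those rows form a zero of $P_{n-1}(n-1,n)$. For odd $q$, Ghasemi, Gross and Kopparty \cite{GGK} conjectured that the permanent vanishes with probability $1/q+o(1)$ as $n\to\infty$. They also estimated the number of zeros of $P_k(k,n)$ for $k=O(\sqrt n)$. Scheinerman \cite{Scheinerman} gave computational evidence for $q=3$. The closest result known to us is due to Hunter, Kwan and Sauermann \cite{HKS}, who proved that the permanent is more uniform than the determinant. We prove the conjecture, also for rings and for entries that are not uniform.

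Let $0<\eta\le1$. We call a random element $\xi$ of a finite ring \textit{$\eta$-balanced} if $|\E\,\psi(\xi)|\le1-\eta$ for every nontrivial additive character $\psi$. Such an $\eta$ exists unless $\xi$ is confined to a coset of a proper additive subgroup.

\begin{theorem}\label{main2}
Let $R$ be a finite commutative ring of odd order. There are $C,c>0$, depending only on $R$ and $\eta$, such that every $n\times n$ matrix $A$ with independent $\eta$-balanced entries in $R$ satisfies
$$
\left|\Pr[\per(A)=b]-\frac1{|R|}\right|\le Ce^{-cn}\qquad\text{for all }b\in R.
$$
If $R=\F_q$ and the entries are uniform, the left side is at most $n^2\big(1-(1-1/q)^3\big)^{\lfloor n/3\rfloor}$.
\end{theorem}

Both proofs take place in the algebra
$$B_N=\F[x_1,\dots,x_N]/(x_1^2,\dots,x_N^2).$$
We write $[\mu]w$ for the coefficient of a square-free monomial $\mu$ in $w\in B_N$. It is classical that if the rows of a matrix are read as linear forms, then the coefficients of their product are the maximal permanents. So both theorems concern the ways in which multiplication by linear forms can fail to be injective.

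Our method comes from the work of Booth, Singh and Vraciu \cite{BSV} on the weak Lefschetz property. They prove injectivity in two steps. First they pass to an initial ideal whose generators of low degree, apart from pure powers, avoid the last variables. Then they extend a surviving monomial by those unused variables and apply a lemma of Eddings and Vraciu. We pass to initial forms in which the permanents no longer involve the last row and column. Extending a surviving monomial by unused variables then produces independent conditions on that row and column.

We record the two steps in the form that we need. The first is a standard property of initial ideals.

\begin{fact}\label{initial}
Let $\F$ be algebraically closed. For $f\in\F[y_1,\dots,y_a,z_1,\dots,z_b]$, let $\mathrm{in}(f)$ be the part of $f$ of highest degree in the variables $z$. Then, for any polynomials $f_1,\dots,f_k$,
$$\dim V(f_1,\dots,f_k)\le\dim V(\mathrm{in}(f_1),\dots,\mathrm{in}(f_k)).$$
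\end{fact}

\begin{proof}
Let $Z$ be a component of $V(f_1,\dots,f_k)$. The closure of $\{(y,\tau z,\tau):(y,z)\in Z,\ \tau\ne0\}$ is irreducible of dimension $\dim Z+1$ and contains points $(y,0,0)$. It therefore meets $\tau=0$ in dimension $\dim Z$. If $f_i$ has degree $e$ in $z$, then $\tau^ef_i(y,z/\tau)$ vanishes on this closure and restricts to $\mathrm{in}(f_i)$ at $\tau=0$.
\end{proof}

For the second step, let $w\in B_N$ be a nonzero form and fix a monomial $\mu$ with $[\mu]w\ne0$. The variables that do not divide $\mu$ will be called \textit{spare}, and so will their coefficients in a linear form.

\begin{lemma}\label{spare}
Let $\ell_1,\dots,\ell_e$ be linear forms, not necessarily distinct, whose coefficients are indeterminates or zero. Let $\nu$ be a product of $e$ distinct spare variables. Then
$$
[\mu\nu](w\,\ell_1\cdots\ell_e)=[\mu]w\cdot[\nu](\ell_1\cdots\ell_e)+h,
$$
where $h$ has degree less than $e$ in the spare coefficients.
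\end{lemma}

\begin{proof}
The left side is the sum of $[\mu\nu/\nu']w\cdot[\nu'](\ell_1\cdots\ell_e)$ over the divisors $\nu'$ of $\mu\nu$ of degree $e$. The degree of such a term in the spare coefficients is at most the number of spare variables in $\nu'$. This number is less than $e$ unless $\nu'=\nu$.
\end{proof}

Section 2 proves Theorem (\ref{main}) and derives its consequences. Section 3 applies the same steps to hafnians. In Section 4 we replace Fact (\ref{initial}) by an inequality between probabilities and obtain Theorem (\ref{main2}). Section 5 shows that the hypotheses on the characteristic are necessary, and that the error in Theorem (\ref{main2}) cannot decay faster than exponentially.

\section{The height of ideals generated by permanents}

Heights do not change under extension of the field, so $\F$ is algebraically closed in this section and the next. We use graphs in order to treat permanents and hafnians together.

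\begin{notation}\label{graphs}
Let $\Gamma$ be a graph on $\{1,\dots,N\}$, and let $A=(a_{ij})$ assign a scalar to each edge.
\begin{enumerate}[itemsep=5pt]
\item $E(A)=\prod_{ij\in\Gamma}(1+a_{ij}x_ix_j)\in B_N$, and $E_r(A)$ is its part of degree $2r$. Thus $E_r(A)$ is a sum over the matchings with $r$ edges, and $E_0(A)=1$.
\item $V_r(\Gamma)=\{A:E_r(A)=0\}$, and $c_r(\Gamma)$ is its codimension. Since $V_0(\Gamma)$ is empty, we put $c_0(\Gamma)=\infty$.
\item Given an edge $ij$, let $\Gamma'$ be the graph obtained by deleting the vertices $i$ and $j$, and let $A'$ be the restriction of $A$ to $\Gamma'$. Summing over the neighbors of $i$ and of $j$ in $\Gamma'$, respectively, put
$$u=\sum_k a_{ik}x_k,\qquad v=\sum_k a_{jk}x_k.$$
We identify the hyperplane $a_{ij}=1$ with the space of triples $(A',u,v)$.
\end{enumerate}
\end{notation}

For the complete bipartite graph $K_{m,n}$, the coefficients of $E_r(A)$ are the $r\times r$ permanents. Our goal is therefore to compute $c_r(K_{m,n})$. We begin by finding enough initial forms.

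\begin{prop}\label{degeneration}
Let $r\ge2$, and let $ij$ be an edge of $\Gamma$. The dimension of $V_r(\Gamma)\cap\{a_{ij}=1\}$ is at most that of the set of triples $(A',u,v)$ satisfying
\begin{equation}\label{limit}
E_{r-1}(A')=0,\qquad u^2v\,E_{r-2}(A')=0,\qquad uv^2E_{r-2}(A')=0.
\end{equation}
\end{prop}

\begin{proof}
Write $E'_k=E_k(A')$. On the hyperplane $a_{ij}=1$ we have
$$E(A)=E(A')(1+x_iu)(1+x_jv)(1+x_ix_j),$$
and hence
$$
E_r(A)=E'_r+x_i\,uE'_{r-1}+x_j\,vE'_{r-1}+x_ix_j\big(E'_{r-1}+uvE'_{r-2}\big).
$$
So $E_r(A)=0$ implies
\begin{equation}\label{three}
uE'_{r-1}=0,\qquad vE'_{r-1}=0,\qquad E'_{r-1}+uvE'_{r-2}=0.
\end{equation}
Multiplying the last equation by $u$ and by $v$, and using the first two, gives
\begin{equation}\label{new}
u^2vE'_{r-2}=0,\qquad uv^2E'_{r-2}=0.
\end{equation}
Apply Fact (\ref{initial}) with the entries of $A'$ as the variables $z$. The coefficients in (\ref{new}) are homogeneous in these variables. In the last equation of (\ref{three}), the coefficients of $E'_{r-1}$ have degree $r-1$ and those of $uvE'_{r-2}$ have degree $r-2$. Thus every nonzero polynomial in (\ref{limit}) is the initial form of a polynomial vanishing on $V_r(\Gamma)\cap\{a_{ij}=1\}$.
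\end{proof}

\begin{example}
Take $r=2$ and the matrix $\left(\begin{smallmatrix}a&b&c\\ d&e&f\end{smallmatrix}\right)$, with $f$ as the chosen edge. The only nonzero coefficient in (\ref{new}) is
$$2cde=d(bf+ce)+e(af+cd)-f(ae+bd).$$
Monomials of this kind were found in $P_2(m,n)$ in \cite{LS}, and related identities among larger permanents are used in \cite{Kirkup}. For determinants one works in an exterior algebra, where $u^2=v^2=0$ and (\ref{new}) says nothing.
\end{example}

The first equation of (\ref{limit}) does not involve $u$ or $v$. We can therefore count the conditions on $A'$ and on $(u,v)$ separately.

\begin{lemma}\label{recursion}
Let $r\ge2$, and let $\Gamma$ be a complete graph or a complete bipartite graph, with at least one edge. Suppose that for every $A'$ with $w=E_{r-2}(A')\ne0$, the set
$$W_w=\{(u,v):u^2vw=uv^2w=0\}$$
has codimension at least $\kappa$. Then
$$c_r(\Gamma)\ge\min\{c_{r-1}(\Gamma')+\kappa,\ c_{r-2}(\Gamma')\}.$$
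\end{lemma}

\begin{proof}
The set $V_r(\Gamma)$ is a cone containing the coordinate axes, so each of its components $X$ is a nonzero cone. Choose an edge $ij$ such that $a_{ij}$ does not vanish identically on $X$. All edges of $\Gamma$ are equivalent under automorphisms, so the hypothesis applies to this edge. The codimension of $X$ equals that of $X\cap\{a_{ij}=1\}$ in the hyperplane $a_{ij}=1$. By Proposition (\ref{degeneration}), it is at least the codimension of the solution set of (\ref{limit}).

The solutions with $E_{r-2}(A')=0$ have codimension at least $c_{r-2}(\Gamma')$. The other solutions project into $V_{r-1}(\Gamma')$, with fibers of the form $W_w$. They have codimension at least $c_{r-1}(\Gamma')+\kappa$.
\end{proof}

To find $\kappa$, we use the spare variables.

\begin{lemma}\label{fiber}
Let $w$ be a nonzero form, and fix a monomial $\mu$ occurring in $w$. Let $\bar u$ and $\bar v$ be obtained from $u$ and $v$ by keeping only the spare variables. Then
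$$\codim W_w\ge\codim\{(\bar u,\bar v):\bar u^2\bar v=\bar u\bar v^2=0\}.$$
\end{lemma}

\begin{proof}
Apply Fact (\ref{initial}) with the spare coefficients of $u$ and $v$ as the variables $z$. Let $\nu$ be a product of three distinct spare variables. If the polynomial $[\nu](\bar u^2\bar v)$ is nonzero, then by Lemma (\ref{spare}) it is a nonzero scalar multiple of the initial form of $[\mu\nu](u^2vw)$. The same holds for $\bar u\bar v^2$. These initial forms do not involve the other coefficients of $u$ and $v$, and the inequality follows.
\end{proof}

We can now compute the height.

\begin{proof}[Proof of Theorem (\ref{main})]
Put $\sigma=m-r+1$. A matrix with $\sigma$ zero rows has no nonzero $r\times r$ permanent, so $c_r(K_{m,n})\le\sigma n$. We prove the opposite inequality by induction on $r$. For $r=1$ the variety is the origin, which has codimension $mn$.

Let $r\ge2$ and $\Gamma=K_{m,n}$, so that $\Gamma'=K_{m-1,n-1}$. The form $u$ involves the $n-1$ column variables, and $v$ involves the $m-1$ row variables. A monomial of $w=E_{r-2}(A')$ uses $r-2$ variables of each kind. Hence $\bar u$ and $\bar v$ are linear forms in disjoint sets of $s=n-r+1$ and $\sigma$ variables. Our hypotheses give $s\ge\sigma$ and $s\ge2$.

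Since $\operatorname{char}\F\ne2$, a linear form has square zero exactly when it has at most one nonzero coefficient. A product of nonzero forms in disjoint sets of variables is nonzero. Therefore $\bar u^2\bar v=\bar u\bar v^2=0$ holds only in the following cases:
\begin{enumerate}[label=(\alph*)]
\item $\bar v=0$, which has codimension $\sigma$;
\item $\bar u=0$, which has codimension $s\ge\sigma$;
\item $\bar u$ and $\bar v$ each have one nonzero coefficient, which has codimension $s+\sigma-2\ge\sigma$.
\end{enumerate}
By Lemma (\ref{fiber}), we may take $\kappa=\sigma$ in Lemma (\ref{recursion}).

The inductive hypothesis gives
$$c_{r-1}(\Gamma')+\sigma=\sigma(n-1)+\sigma=\sigma n.$$
If $r=2$, then $c_{r-2}(\Gamma')=\infty$. If $r\ge3$, then $\sigma\le n-2$, and the inductive hypothesis gives
$$c_{r-2}(\Gamma')=(\sigma+1)(n-1)>\sigma n.$$
In both cases Lemma (\ref{recursion}) yields $c_r(\Gamma)\ge\sigma n$.
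\end{proof}

The first consequence settles the problem of the singular locus.

\begin{corollary}\label{sing}
Let $\operatorname{char}\F\ne2$ and $n\ge2$. The singular locus of the hypersurface $\per(A)=0$ has codimension $2n$ in the space of $n\times n$ matrices.
\end{corollary}

\begin{proof}
The partial derivatives of the permanent generate $P_{n-1}(n,n)$, and this ideal contains the permanent by expansion along a row. Apply Theorem (\ref{main}).
\end{proof}

Next we prove the conjecture of \cite{BCMV}, in a stronger form.

\begin{corollary}\label{ci}
Let $\operatorname{char}\F\ne2$ and $k\ge1$. The maximal permanents of a generic $k\times(k+1)$ matrix form a regular sequence and generate a radical ideal.
\end{corollary}

\begin{proof}
Put $n=k+1$, and let $f_j$ be the permanent omitting column $j$. The $n$ forms $f_j$ generate an ideal of height $n$, so they form a regular sequence. Each component $Z$ of their zero set has dimension $n^2-2n$.

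Adjoin a last row $(z_1,\dots,z_n)$. The permanent of the resulting square matrix is $\sum_jz_jf_j$, and its singular locus is defined by
$$f_1=\dots=f_n=0,\qquad\sum_jz_j\nabla f_j=0.$$
If the gradients $\nabla f_j$ were dependent at every point of $Z$, this locus would have dimension at least $n^2-2n+1$, contrary to Corollary (\ref{sing}). So the complete intersection is generically smooth. It has no embedded primes, and is therefore reduced.
\end{proof}

The \textit{strength} of a form $f$ is the least $s$ such that $f=g_1h_1+\dots+g_sh_s$, with all $g_i,h_i$ forms of positive degree. Bounding it through the singular locus is a standard device; see \cite{AH,Kumar}.

\begin{corollary}
If $\operatorname{char}\F\ne2$ and $n\ge2$, the $n\times n$ permanent has strength exactly $n$.
\end{corollary}

\begin{proof}
Expansion along a row gives $s\le n$. In any decomposition, the common zeros of the $g_i$ and $h_i$ have codimension at most $2s$ and lie in the singular locus. Hence $2s\ge2n$.
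\end{proof}

\section{The height of ideals generated by hafnians}

For the complete graph $K_N$, we view $A$ as a symmetric matrix with zero diagonal. The coefficients of $E_r(A)$ are then the hafnians of its principal $2r\times2r$ submatrices. In this section we obtain a lower bound for $c_r(K_N)$ which is exact for the singular locus. The one new feature is that $u$ and $v$ involve the same variables.

\begin{lemma}\label{same}
Let $\operatorname{char}\F\ne2,3$ and $s\ge4$. The pairs of linear forms in $B_s$ with $u^2v=uv^2=0$ form a set of dimension at most $s$.
\end{lemma}

\begin{proof}
The pairs with $u=0$ or $v=0$ have dimension $s$. For the others, let $\supp$ denote the set of indices of the nonzero coefficients. By symmetry we may assume $e=|\supp u|\ge|\supp v|\ge1$. The pairs with $e\le2$ have dimension at most $4$.

Suppose $e\ge3$. Since $u^2\ne0$, the equation $u^2v=0$ forces $\supp v\subseteq\supp u$. For $i\in\supp u$, let $z_i=[x_i]v/[x_i]u$. The two equations say that
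$$z_i+z_j+z_k=0,\qquad z_iz_j+z_iz_k+z_jz_k=0$$
for all distinct $i,j,k\in\supp u$. If $e\ge4$, the first of these makes all $z_i$ equal, with $3z_i=0$. This contradicts $v\ne0$. If $e=3$, then $z$ lies on one of two lines, so these pairs have dimension $4$.
\end{proof}

\begin{theorem}\label{haf}
Let $\operatorname{char}\F\ne2,3$, let $r\ge1$, and suppose $s=N-2r+2\ge4$. Then
$$c_r(K_N)\ge\binom s2+(r-1)s.$$
For even $N\ge4$, the singular locus of the $N\times N$ hafnian has codimension exactly $2N-2$.
\end{theorem}

\begin{proof}
We use induction on $r$. For $r=1$ we have $s=N$ and equality holds. For $r\ge2$, a monomial of $E_{r-2}(A')$ leaves $s$ spare variables among the vertices of $\Gamma'=K_{N-2}$. Lemmas (\ref{fiber}) and (\ref{same}) allow us to take $\kappa=s$ in Lemma (\ref{recursion}). By induction,
$$c_{r-1}(K_{N-2})+s\ge\binom s2+(r-1)s.$$
The other term in the minimum is infinite for $r=2$. For $r\ge3$ it satisfies
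$$c_{r-2}(K_{N-2})\ge\binom{s+2}2+(r-3)(s+2)=\binom s2+(r-1)s+(2r-5).$$
This proves the inequality.

The singular locus is $V_r(K_N)$ with $r=N/2-1$ and $s=4$, so its codimension is at least $2N-2$. It contains every matrix whose last two rows and columns vanish and whose remaining block has hafnian zero. These matrices have codimension $(2N-3)+1$.
\end{proof}

\section{Equidistribution of the permanent in odd characteristic}

\begin{notation}
Let $q$ be an odd prime power, let $\F=\F_q$, and let $0<\eta\le1$.
\begin{enumerate}[itemsep=5pt]
\item A \textit{lazy} random element of $\F_q$ is chosen uniformly with probability $\eta$, and is set to zero otherwise. Every nontrivial character has mean $1-\eta$ on it, so it is $\eta$-balanced. Its likeliest value is $0$, which has probability $\alpha=1-\eta+\eta/q<1$.
\item $\theta=1-(1-\alpha)^2$ and $\beta=1-(1-\alpha)^3$. Note that $\beta=\theta+(1-\theta)\alpha$ and $\alpha\le\beta<1$.
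\item A \textit{lazy linear form} is one with independent lazy coefficients. We let $p(k,N)$ be the probability that $k$ independent lazy linear forms in $B_N$ have product zero. In particular, $p(0,N)=0$.
\end{enumerate}
\end{notation}

We shall deduce Theorem (\ref{main2}) from the following estimate.

\begin{theorem}\label{product}
For all $n\ge1$, we have $p(n-1,n)\le n^2\beta^{\lfloor n/3\rfloor}$.
\end{theorem}

Its proof needs three lemmas. The first takes the place of Fact (\ref{initial}): discarding terms of lower degree can only make vanishing more likely. Comparison with a lazy distribution is familiar from \cite{KKS}, and the removal of lower terms from multilinear forms appears in \cite{Lovett}.

\begin{lemma}\label{compare}
Let $\xi\in\F_q^N$ have independent $\eta$-balanced coordinates, and let $\zeta\in\F_q^N$ have independent lazy coordinates. For every linear map $L:\F_q^N\to\F_q^M$ and every $b\in\F_q^M$,
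$$\Pr[L\xi=b]\le\Pr[L\zeta=0].$$
\end{lemma}

\begin{proof}
Fix a nontrivial additive character $\psi$. Fourier inversion gives
$$\Pr[L\xi=b]=q^{-M}\sum_{\lambda\in\F_q^M}\psi(-\lambda\cdot b)\prod_{i=1}^N\E\,\psi\big((L^T\lambda)_i\,\xi_i\big).$$
If $L^T\lambda$ has $k$ nonzero coordinates, the term indexed by $\lambda$ has absolute value at most $(1-\eta)^k$. This is exactly the corresponding term for $\Pr[L\zeta=0]$.
\end{proof}

The second lemma uses the spare variables.

\begin{lemma}\label{random spare}
Let $w\in B_N$ be a nonzero form of degree $N-s$, and let $\ell$ be a lazy linear form.
\begin{enumerate}[label=(\alph*)]
\item $\Pr[w\ell=0]\le\alpha^s$.
\item If $s\ge2$, then $\Pr[w\ell^2=0]\le\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a monomial $\mu$ occurring in $w$, and write $\ell=\sum z_ix_i$. For (a), condition on the coefficients that are not spare. By Lemma (\ref{spare}), for each of the $s$ spare variables $x_i$, the equation $[\mu x_i](w\ell)=0$ determines $z_i$.

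For (b), choose two spare variables $x_i,x_j$, and condition on all coefficients except $z_i,z_j$. By Lemma (\ref{spare}),
$$[\mu x_ix_j](w\ell^2)=(b_0z_i+b_1)z_j+b_2z_i+b_3$$
for constants $b_0,\dots,b_3$ with $b_0=2[\mu]w\ne0$. With probability at least $1-\alpha$ we have $b_0z_i+b_1\neq0$. Given any such $z_i$, the whole expression is nonzero with probability at least $1-\alpha$.
\end{proof}

Applying (a) to the first factor at which a product becomes zero, we get
\begin{equation}\label{crude}
p(k,N)\le k\,\alpha^{N-k+1}\qquad(0\le k\le N).
\end{equation}
This is useful only when $N-k$ is large. The third lemma, a counterpart of Lemma (\ref{recursion}), lets us increase $N-k$.

\begin{lemma}\label{step}
If $2\le k<N$, then
$$p(k,N)\le k\alpha^{k-1}+\theta\,p(k-1,N-1)+(1-\theta)\,p(k-2,N-1).$$
\end{lemma}

\begin{proof}
Write the $k$ factors as $\ell_j+t_jx_N$, where $\ell_j$ is a lazy linear form in $B_{N-1}$. The probability that at most one $t_j$ is nonzero is at most $k\alpha^{k-1}$. Otherwise, condition on all the $t_j$ and renumber so that $t_1t_2\ne0$.

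For $j\ge3$, fix the other factors and call their product $h$. The condition $h\ell_j=-t_jhx_N$ is an inhomogeneous linear equation for $\ell_j$. By Lemma (\ref{compare}), replacing $t_j$ by $0$ does not decrease its probability. Do this for $j=3,\dots,k$, and put $w=\ell_3\cdots\ell_k$. It remains to bound the probability that $w(\ell_1+t_1x_N)(\ell_2+t_2x_N)=0$, that is,
$$w\ell_1\ell_2=0,\qquad w(t_1\ell_2+t_2\ell_1)=0.$$
Multiplying the second equation by $\ell_1$ and using the first gives $w\ell_1^2=0$, as in (\ref{new}).

Given $w$ and $\ell_1$, Lemma (\ref{compare}) shows that the second equation has probability at most $\Pr[w\ell_2=0\mid w]$. The probability we want is therefore at most
$$\E\Big(\Pr[w\ell_1^2=0\mid w]\cdot\Pr[w\ell_2=0\mid w]\Big).$$
A nonzero $w$ leaves $(N-1)-(k-2)\ge2$ spare variables in $B_{N-1}$. By Lemma (\ref{random spare})(b), this expectation is at most
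$$\Pr[w=0]+\theta\Pr[w\ne0,\ w\ell_2=0]=(1-\theta)\Pr[w=0]+\theta\Pr[w\ell_2=0].$$
The last two probabilities are $p(k-2,N-1)$ and $p(k-1,N-1)$.
\end{proof}

\begin{proof}[Proof of Theorem (\ref{product})]
Let $T=\lfloor n/3\rfloor$. The claim is trivial if $T=0$. Otherwise apply Lemma (\ref{step}) for $T$ rounds, starting from $(k,N)=(n-1,n)$. Every pair to which it is applied has $k<N$ and
$$k\ge n-1-2(T-1)\ge T+1\ge2.$$
The weights $\theta$ and $1-\theta$ add up to $1$, so each round contributes an error of at most $n\alpha^T$. Hence
$$p(n-1,n)\le Tn\alpha^T+\sum_{j=0}^T\binom Tj\theta^{T-j}(1-\theta)^j\,p(n-1-T-j,\ n-T).$$
By (\ref{crude}), the last factor is at most $n\alpha^j$. The sum is then at most $n(\theta+(1-\theta)\alpha)^T=n\beta^T$. We conclude that $p(n-1,n)\le(T+1)n\beta^T\le n^2\beta^T$.
\end{proof}

The first assertion of Theorem (\ref{main2}) remains true when terms of lower degree are added to the permanent, and we prove it in that form.

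\begin{theorem}\label{perturbed}
Let $R$ and $A$ be as in Theorem (\ref{main2}). Let $h$ be a polynomial over $R$ in the entries of $A$, of total degree less than $n$ and of degree at most one in each row. Put $f=\per+h$. Then
$$\left|\Pr[f(A)=b]-\frac1{|R|}\right|\le Ce^{-cn}\qquad\text{for all }b\in R,$$
where $C,c>0$ depend only on $R$ and $\eta$.
\end{theorem}

\begin{proof}
By Fourier inversion, it suffices to bound $|\E\,\psi(f(A))|$ for each nontrivial additive character $\psi$ of $R$. The elements $a$ for which $\psi$ is trivial on $aR$ form a proper ideal. Choose a maximal ideal $\mathfrak m$ containing it. Then $R/\mathfrak m=\F_q$ with $q$ odd, and the entries of $A$ remain $\eta$-balanced modulo $\mathfrak m$.

Write $f=f_0+\sum_ja_{nj}f_j$, where $f_0,\dots,f_n$ depend only on the first $n-1$ rows. Let $\Phi\in\F_q^n$ be the reduction of $(f_1,\dots,f_n)$, and let $|\Phi|$ be its number of nonzero coordinates. If $f_j\notin\mathfrak m$, the character $a\mapsto\psi(f_ja)$ is nontrivial. Averaging over the last row gives
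\begin{equation}\label{bias}
|\E\,\psi(f(A))|\le\E\,(1-\eta)^{|\Phi|}.
\end{equation}

The map $\Phi$ is affine in each of the first $n-1$ rows. Apply Lemma (\ref{compare}) to these rows one after another. Each application makes one row lazy and keeps only the terms that are linear in that row. A term of $\Phi$ coming from $h$ has degree at most $n-2$, so it omits some row and is discarded. The terms that remain are the maximal permanents of the first $n-1$ rows. Therefore
$$\Pr[\Phi=z]\le p(n-1,n)\qquad\text{for every }z\in\F_q^n.$$

Let $0<\delta<1/2$ and $H(\delta)=-\delta\log\delta-(1-\delta)\log(1-\delta)$. At most $e^{H(\delta)n}q^{\delta n}$ vectors $z$ have $|z|\le\delta n$. By (\ref{bias}) and Theorem (\ref{product}),
$$|\E\,\psi(f(A))|\le(1-\eta)^{\delta n}+e^{H(\delta)n}q^{\delta n}\,n^2\beta^{\lfloor n/3\rfloor}.$$
Choose $\delta$ so small that $e^{H(\delta)}q^{\delta}\beta^{1/3}<1$. Then both terms decay exponentially, at rates depending only on $q$ and $\eta$.
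\end{proof}

\begin{proof}[Proof of Theorem (\ref{main2})]
The first assertion is Theorem (\ref{perturbed}) with $h=0$. Uniform entries in $\F_q$ are lazy with $\eta=1$ and $\alpha=1/q$. Given the first $n-1$ rows, the permanent is zero if their product in $B_n$ is zero, and is uniform otherwise. Thus
\begin{equation}\label{exact}
\Pr[\per(A)=b]-\frac1q=\Big(\mathbf 1_{b=0}-\frac1q\Big)\,p(n-1,n),
\end{equation}
and the second assertion follows from Theorem (\ref{product}).
\end{proof}

The lower terms allowed in Theorem (\ref{perturbed}) let us count matchings in graphs that are not bipartite.

\begin{corollary}
Fix an odd integer $M\ge3$ and a real number $0<\rho<1$. Keep each edge of $K_{n,n}$, or of $K_{2n}$, independently with probability $\rho$. The number of perfect matchings of the resulting graph lies in any given class modulo $M$ with probability $1/M+O(e^{-cn})$, for some $c>0$ depending on $M$ and $\rho$.
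\end{corollary}

\begin{proof}
The indicator of an edge is $\eta$-balanced in $\mathbb Z/M$ for some $\eta>0$. For $K_{n,n}$, the count is the permanent of the matrix of indicators. For $K_{2n}$, split the vertices into two halves and condition on the edges inside the halves. If $A$ records the edges between the halves, the count is $\per(A)+h(A)$, where $h$ counts the matchings that use an edge inside a half. This $h$ satisfies the hypotheses of Theorem (\ref{perturbed}).
\end{proof}

\section{Failure in characteristic two and limits on the rate}

Both main proofs use the fact that the square of a linear form is usually nonzero. In characteristic $2$ every such square vanishes, and both theorems fail.

\begin{obs}
\begin{enumerate}[label=(\alph*)]
\item If $\operatorname{char}\F=2$, the formula of Theorem (\ref{main}) fails for every $r\ge2$.
\item If $R$ is a finite commutative ring of even order, the permanent of a uniformly random matrix over $R$ is not asymptotically uniform.
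\end{enumerate}
\end{obs}

\begin{proof}
Permanents and determinants agree in characteristic $2$, so the height in (a) is $(m-r+1)(n-r+1)$. In (b), the ring $R$ has a residue field $\F_q$ with $q$ even. For $n\geq2$, the image of the permanent in this field is zero with probability
$$1-\prod_{i=1}^n(1-q^{-i})\ge\frac1q+\Big(1-\frac1q\Big)\frac1{q^2}.\qedhere$$
\end{proof}

In odd characteristic, the next result shows that the error cannot decay faster than exponentially in $n$. It also gives the exact order of the error as a function of $q$ when $n$ is fixed.

\begin{prop}\label{rate}
Let $q$ be odd, let $n\ge2$, and let $A$ be a uniformly random $n\times n$ matrix over $\F_q$. Then
$$\Big(1-\frac1q\Big)q^{-n}\le\Pr[\per(A)=0]-\frac1q\le(n-1)^nq^{-n}.$$
\end{prop}

\begin{proof}
By (\ref{exact}), it suffices to show that $q^{-n}\le p(n-1,n)\le(n-1)^nq^{-n}$. The lower bound is the probability that the first row vanishes. By Corollary (\ref{ci}), the zeros of $P_{n-1}(n-1,n)$ form an affine variety of pure codimension $n$ and degree $(n-1)^n$. An affine variety of pure dimension $d$ and degree $D$ has at most $Dq^d$ points over $\F_q$ (see \cite{LR}), which gives the upper bound.
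\end{proof}

\begin{remark}
For fixed $q$ we have not determined the best base of the exponential. By Theorem (\ref{main2}) and Proposition (\ref{rate}), it lies between $1/q$ and $\big(1-(1-1/q)^3\big)^{1/3}$. We expect the value $1/q$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABV} J. Alper, T. Bogart and M. Velasco, \textit{A lower bound for the determinantal complexity of a hypersurface}, Found. Comput. Math. \textbf{17} (2017), 829--836.

\bibitem{AH} T. Ananyan and M. Hochster, \textit{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. \textbf{33} (2020), 291--309.

\bibitem{BSV} M. D. Booth, P. Singh and A. Vraciu, \textit{On the Weak Lefschetz Property for ideals generated by powers of general linear forms}, arXiv preprint, October 2024.

\bibitem{BCMV} A. Boralevi, E. Carlini, M. Micha\l ek and E. Ventura, \textit{On the codimension of permanental varieties}, Adv. Math. \textbf{461} (2025).

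\bibitem{GGK} F. Ghasemi, G. Gross and S. Kopparty, \textit{Permanental rank versus determinantal rank of random matrices over finite fields}, APPROX/RANDOM 2025.

\bibitem{HKS} Z. Hunter, M. Kwan and L. Sauermann, \textit{Permanents of random matrices over finite fields}, arXiv preprint, 2026.

\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi, \textit{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. \textbf{8} (1995), 223--240.

\bibitem{Kirkup} G. A. Kirkup, \textit{Minimal primes over permanental ideals}, Trans. Amer. Math. Soc. \textbf{360} (2008), 3751--3770.

\bibitem{Kumar} M. Kumar, \textit{A quadratic lower bound for homogeneous algebraic branching programs}, Comput. Complexity \textbf{28} (2019), 409--435.

\bibitem{LR} G. Lachaud and R. Rolland, \textit{On the number of points of algebraic sets over finite fields}, J. Pure Appl. Algebra \textbf{219} (2015), 5117--5136.

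\bibitem{Landsberg} J. M. Landsberg, \textit{Geometry and Complexity Theory}, Cambridge University Press, 2017.

\bibitem{LS} R. C. Laubenbacher and I. Swanson, \textit{Permanental ideals}, J. Symbolic Comput. \textbf{30} (2000), 195--205.

\bibitem{Lovett} S. Lovett, \textit{The analytic rank of tensors and its applications}, Discrete Anal. (2019), Paper No. 7.

\bibitem{Scheinerman} D. Scheinerman, \textit{Fast computation of permanents over $\F_3$ via $\F_2$ arithmetic}, arXiv preprint, 2024.

\bibitem{vzG} J. von zur Gathen, \textit{Permanent and determinant}, Linear Algebra Appl. \textbf{96} (1987), 87--100.

\end{thebibliography}

\end{document}
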